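\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{examp}[prop]{Example}
\newtheorem{remar}[prop]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\val}{val}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\bl}{\boldsymbol\lambda}

\title[Automorphic points with small Hecke field]{On the number of automorphic points with small Hecke field in global deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

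\begin{document}

\begin{abstract}
We bound the number of points of a global Galois deformation space which come from cuspidal automorphic representations of $\GL_n$ of fixed weight, conductor $N$ and field of rationality of bounded degree. There are $N^{o(1)}$ of them if the residual representation is fixed. For any residual representation, there are $O(N^\varepsilon)$ in a $p$-adic ball whose radius is small in terms of $\varepsilon$. We deduce a power saving, on average over the level and in every weight, in Serre's problem on the number of newforms with rational coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Emerton and Pa\v{s}k\={u}nas \cite{EP} prove that the classical points of one fixed weight are Zariski dense in the Hecke algebra of a definite unitary group, when the level at $p$ is allowed to grow. The points whose field of rationality has bounded degree behave in the opposite way: there are only finitely many of them \cite{ST}. This paper bounds their number as the conductor varies. We show that, inside a single deformation space, it is smaller than any power of the conductor.

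We now set up the statements. Let $F$ be a totally real or CM field, let $p$ be a prime, and fix an embedding $\iota$ of $\overline\QQ\subset\mathbb C$ into $\Qpbar$. Fix integers $n,d\ge1$ and a weight $\xi$. Let $\Sigma(N)$ be the set of regular algebraic cuspidal automorphic representations $\Pi$ of $\GL_n(\mathbb A_F)$ of weight $\xi$, such that the norm of the conductor of $\Pi$ divides $N$ and the field of rationality satisfies $[\QQ(\Pi):\QQ]\le d$.

By \cite{HLTT}, \cite{Scholze} there is a semisimple representation $\rho_\Pi:G_F\to\GL_n(\Qpbar)$ attached to $\Pi$ and $\iota$. There is a finite extension $L$ of $\QQ_p$, independent of $N$ and $\Pi$, such that $\rho_\Pi$ is conjugate to a representation over the ring of integers $\OO$ of $L$ (Lemma \ref{model}). We call any such conjugate a \emph{model} of $\rho_\Pi$. Let $\varpi$ be a uniformizer of $\OO$, and let $\omega(N)$ be the number of primes dividing $N$. Constants may depend on $F$, $p$, $n$, $d$, $\xi$ and $L$.

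\begin{thm}\label{A}
\begin{itemize}
\item[(i)] For every $\varepsilon>0$ there are an integer $a$ and a constant $C$ with the following property. For all $N$ and all continuous $\tau:G_F\to\GL_n(\OO/\varpi^a)$, at most $CN^\varepsilon$ elements $\Pi$ of $\Sigma(N)$ are such that $\rho_\Pi$ has a model lifting $\tau$.
\item[(ii)] Let $\bar r:G_F\to\GL_n(\overline\FF_p)$ be continuous and semisimple. There is a constant $C$ such that, for all $N$, the number of $\Pi\in\Sigma(N)$ for which $\rho_\Pi$ has semisimplified reduction $\bar r$ is at most
$$\Bigl(2+\frac{\log N}{s}\Bigr)^{Cs},\qquad s=1+\omega(N).$$
\end{itemize}
\end{thm}

\begin{remar}
The bound in (ii) is a power of $\log N$ when $N$ is prime, and for large $N$ it is always at most
$$\exp\bigl(O(\log N\,\log\log\log N/\log\log N)\bigr).$$
This is sharp up to the triple logarithm. If $F=\QQ$ and $p=2$, then the quadratic twists of a single $\Pi$ contribute $\exp(c\log N/\log\log N)$ for infinitely many $N$.
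\end{remar}

\begin{remar}
The constants in (i) do not depend on $\tau$, which may be ramified at every prime dividing $N$. Thus (i) is a weak form, valid in all ranks, of the Frey--Mazur principle that an elliptic curve should be determined up to isogeny by its torsion of one fixed large level. Neither part assumes self-duality, or any condition on $p$ or on the residual image.
\end{remar}

Serre \cite[p.\,89]{Serre} asked whether the number of eigenforms of level $N$ with coefficient field of bounded degree is smaller, by a power, than the number of all eigenforms. Let $r_k(N)$ be the number of newforms in $S_k(\Gamma_0(N))$ with rational coefficients. The number of all newforms of level at most $X$ has order of magnitude $X^2$.

\begin{thm}\label{B}
Let $k\ge2$ be even. For every $\varepsilon>0$ there is $\delta>0$ such that $r_k(N)\le N^\varepsilon$ for all but $O(X^{1-\delta})$ of the integers $N\le X$. In particular, there is $\delta_k>0$ such that
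$$\sum_{N\le X}r_k(N)\ll X^{2-\delta_k}.$$
\end{thm}

For arbitrary $n$ and $d$ the method reduces Serre's question to a problem about number fields. The discriminant multiplicity conjecture (see \cite{Duke}, \cite{PTW}) predicts that, for each $r$ and each $\varepsilon>0$, there are $O(|D|^\varepsilon)$ number fields of degree $r$ and discriminant $D$.

\begin{thm}\label{C}
The discriminant multiplicity conjecture implies that $|\Sigma(N)|\ll_\varepsilon N^\varepsilon$ for every $\varepsilon>0$.
\end{thm}

\begin{remar}
These results fall short of a full answer to Serre's question. We do not obtain an unconditional power saving at every level, and Theorem \ref{B} is restricted to $d=1$. Nor do we settle the question raised in \cite[\S5.1]{EP}, whether the Hecke algebra of an arbitrary group compact at infinity is noetherian.
\end{remar}

\subsection{The idea of the proof}
The lifts of $\tau$ which are unramified outside a fixed finite set lie in a ball of radius $|\varpi|^a$ and of some dimension $t$. Every polynomial in the Hecke eigenvalues is given by a power series on this ball.

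Given $m$ automorphic points, we evaluate $m$ such polynomials at them and take the determinant. It is an algebraic integer, and it is divisible by a high power of $p$ as soon as $m$ exceeds the number of monomials of low degree in $t$ variables. Rankin--Selberg theory lets us choose the polynomials so that the determinant is non-zero and all its conjugates have size $N^{O(m)}$. Comparing the two estimates gives
$$m\ll\binom{t+J}{t},\qquad J\asymp\frac{\log N}{a}.$$
One always has $t\ll\log N$. The binomial coefficient is therefore a small power of $N$ if either $a$ is large or $t/\log N$ is small. The first case gives Theorem \ref{A}(i), and the second gives the other results.

\subsection{Historical remarks}
Finiteness of the set of Galois representations with integral Frobenius traces, fixed weight and fixed ramification set goes back to Faltings \cite{Faltings} and Deligne \cite{Deligne}. Their argument counts the possible traces at finitely many test primes. For general $N$ it does not give less than a power of $N$, even if $\bar r$ is fixed and the Riemann hypothesis is assumed.

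Serre \cite{Serre} proved that eigenforms of bounded degree have density zero along levels prime to a fixed prime. Shin and Templier \cite{ST} extended this to classical groups, and Sarnak and Zubrilina \cite{SZ} sharpened it for $\GL_2$. These papers use equidistribution of Hecke eigenvalues, and they save less than any power of $N$. Conjectures and data can be found in \cite{CM}.

Rational newforms of weight $2$ correspond to elliptic curves, and there one can use Weierstrass equations. Brumer and Silverman \cite{BS} and Helfgott and Venkatesh \cite{HV} obtain power savings at every level. Duke and Kowalski \cite{DK} prove $\sum_{N\le X}r_2(N)\ll X^{1+\varepsilon}$. So Theorem \ref{B} is new only for $k>2$, where no such equations are available.

The determinant estimate is that of Bombieri and Pila \cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}. The idea of lowering an exponent by fixing a level structure occurs in \cite{ELV}, for integral points of bounded height on moduli spaces. Our proof of non-vanishing is Brumley's argument for effective multiplicity one \cite{Brumley}, applied to many representations at once, as in the large sieve of \cite{DK}. That discriminant multiplicities control torsion in class groups is explained in \cite{PTW}. What we add is the use of a deformation space in place of a moduli variety, with Hecke eigenvalues as its integral coordinates.

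\subsection{The plan of the paper}
Section \ref{generalities} contains the $p$-adic estimates and section \ref{independence} the archimedean one. They are combined in Theorem \ref{count} of section \ref{counting}. Theorems \ref{A}, \ref{B} and \ref{C} are deduced in section \ref{applications}.

\section{Generalities}\label{generalities}

In sections \ref{generalities}--\ref{counting}, $F$ is an arbitrary number field, unless we say otherwise. We let $S$ be a finite set of finite places of $F$ containing those above $p$, and we write $q_v$ for the norm of a place $v$. Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and the infinite places. Let $L\subset\Qpbar$ be a finite extension of $\QQ_p$, with ring of integers $\OO$, uniformizer $\varpi$, residue field $\FF$ and ramification index $e$. We normalize the valuation by $\val(p)=1$.

\subsection{Determinants}

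\begin{lem}\label{det}
Let $f_1,\dots,f_m\in\OO[[X_1,\dots,X_t]]$ and let $a\ge1$. Let $A$ be an $m\times m$ matrix over $\overline\ZZ_p$. Assume that $r$ of its rows have the form $(f_1(x),\dots,f_m(x))$ with $x\in(\varpi^a\OO)^t$. Then for every integer $J\ge0$
$$\val(\det A)\ge\frac{a(J+1)}{e}\left(r-\binom{t+J}{t}\right).$$
\end{lem}

\begin{proof}
Let $H=\binom{t+J}{t}$, the number of monomials of degree at most $J$. Write $(f_1,\dots,f_m)=\sum_\nu c_\nu X^\nu$ with $c_\nu\in\OO^m$. Each of the $r$ rows is a sum $y+z$, where $y$ lies in the $\OO$-span of the $H$ vectors $c_\nu$ with $|\nu|\le J$, and $z\in\varpi^{a(J+1)}\OO^m$. Expand $\det A$ multilinearly in these rows. A term containing more than $H$ of the vectors $y$ is zero. Every other term contains at least $r-H$ of the vectors $z$.
\end{proof}

For real $T,U>0$ we put
$$\phi(T,U)=T\log(1+U/T)+U\log(1+T/U).$$
This function is symmetric, homogeneous of degree one and increasing in each variable. Since $\log(1+x)\le x$, we have
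\begin{equation}\label{phi}
\phi(T,U)\le T\bigl(1+\log(1+U/T)\bigr).
\end{equation}
In particular, $\phi(T,U)\to0$ when one variable tends to $0$ and the other is fixed.

\begin{lem}\label{binom}
If $t\le T$ and $J\le U$, then $\log\binom{t+J}{t}\le\phi(T,U)$.
\end{lem}

\begin{proof}
Take logarithms in $\binom{t+J}{t}x^t(1-x)^J\le1$, with $x=T/(T+U)$.
\end{proof}

\subsection{Rationality}

\begin{lem}\label{model}
Given $n$ and $d$, one may choose $L$ so that the following holds. Let $\rho:G_F\to\GL_n(\Qpbar)$ be continuous and semisimple, with traces in an extension of $\QQ_p$ of degree at most $d$. Then $\rho$ has a model over $\OO$.
\end{lem}

\begin{proof}
Let $L_0$ be the field of traces and let $B$ be the $L_0$-span of the image of $\rho$. The trace form is non-degenerate on the $\Qpbar$-span of the image. Hence a basis of that span chosen inside the image is an $L_0$-basis of $B$. So $B$ is a semisimple $L_0$-algebra of dimension at most $n^2$. It is split by an extension of degree bounded in terms of $n$, and $\rho$ can be realised over this extension. Since $\QQ_p$ has finitely many extensions of bounded degree, one field $L$ contains them all. By compactness, $\rho$ preserves an $\OO$-lattice.
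\end{proof}

\subsection{Coordinates on deformation spaces}
Let $\rhobar:G_{F,S}\to\GL_n(\FF)$ be continuous. Let $t(\rhobar)$ be the dimension of the $\FF$-vector space of its continuous lifts to $\GL_n(\FF[\epsilon]/(\epsilon^2))$. It is finite by Lemmas \ref{tangent} and \ref{cft} below. The lifts of $\rhobar$ are therefore classified by a framed deformation ring $R^\square$, which is a quotient of a power series ring over $\OO$ in $t(\rhobar)$ variables, see \cite{Mazur}.

\begin{lem}\label{coordinates}
Let $\tau:G_{F,S}\to\GL_n(\OO/\varpi^a)$ be a lift of $\rhobar$, and let $t=t(\rhobar)$. There are matrices $\tilde\rho(g)$ over $\OO[[X_1,\dots,X_t]]$, for $g\in G_{F,S}$, with the following property. For every lift $\rho:G_{F,S}\to\GL_n(\OO)$ of $\tau$ there is $x\in(\varpi^a\OO)^t$ such that $\rho(g)=\tilde\rho(g)(x)$ for all $g$.
\end{lem}

\begin{proof}
We may assume that $\tau$ has a lift $\rho_0$ to $\OO$. Choose a surjection $\OO[[X_1,\dots,X_t]]\to R^\square$. After translating the variables by elements of $\varpi\OO$, we may assume that $\rho_0$ is the point $X=0$. Let $\tilde\rho(g)$ be any preimage of the value at $g$ of the universal lift. The homomorphisms $R^\square\to\OO$ classifying $\rho$ and $\rho_0$ agree modulo $\varpi^a$, because both reductions classify $\tau$. So the coordinates of $\rho$ lie in $\varpi^a\OO$.
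\end{proof}

\subsection{The number of coordinates}
For a finite extension $M$ of $F$ unramified outside $S$ and the infinite places, put $g(M)=\dim_{\FF_p}\Hom(G_{M,S},\FF_p)$.

\begin{lem}\label{tangent}
Assume that $M/F$ is Galois, and let $u=g(M)+[M:F]$. There are at most $|\GL_n(\FF)|^u$ continuous homomorphisms $\rhobar:G_{F,S}\to\GL_n(\FF)$ such that $\rhobar(G_{M,S})$ is a $p$-group. Each of them satisfies $t(\rhobar)\le n^2u$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the quotient of $G_{F,S}$ by the kernel of the map from $G_{M,S}$ to its maximal pro-$p$ quotient. By the Burnside basis theorem, $\Gamma$ is topologically generated by $u$ elements. Both $\rhobar$ and its lifts to $\FF[\epsilon]/(\epsilon^2)$ map $G_{M,S}$ to a $p$-group. They therefore factor through $\Gamma$, and are determined by their values on these generators.
\end{proof}

\begin{lem}\label{cft}
We have
$$g(M)\le\dim_{\FF_p}\Cl(M)[p]+[M:\QQ]\,(|S|+2).$$
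If $\prod_{v\in S}q_v\le Q$, then $g(M)\ll\log Q$, with a constant depending only on $F$, $p$ and $[M:F]$.
\end{lem}

\begin{proof}
The first assertion follows from class field theory. Indeed, each real place of $M$ contributes at most $1$. A finite place $w$ above $S$ contributes the $p$-rank of $\OO_{M_w}^\times$, which is at most $1$ if $w\nmid p$ and at most $1+[M_w:\QQ_p]$ if $w\mid p$.

For the second assertion, the exponent of any prime in the discriminant $D_M$ is bounded in terms of $[M:\QQ]$. Hence $\log|D_M|\ll\log Q$, and Minkowski's bound gives $\log|\Cl(M)|\ll\log Q$. Finally, $2^{|S|}\le Q$.
\end{proof}

\section{Linear independence \`a la Brumley}\label{independence}

Let $Q\ge2$ be an integer with $\prod_{v\in S}q_v\le Q$. Let $\mathcal A(S,Q)$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL_n(\mathbb A_F)$ which are unramified at the finite places outside $S$, have analytic conductor at most $Q$, and have central character trivial on the diagonally embedded $\mathbb R_{>0}$. For $v\notin S$ let $\alpha_v(\pi)$ be the $n$-tuple of Satake parameters.

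We will use the following standard facts, collected in \cite[\S1]{Brumley}. Let $\pi,\pi'\in\mathcal A(S,Q)$, and let $L(s,\pi\times\tilde\pi')$ be the finite part of their Rankin--Selberg $L$-function.
\begin{itemize}
\item[(a)] The inverse of its Euler factor at $v$ is a product of at most $n^2$ terms $1-\gamma q_v^{-s}$ with $|\gamma|\le q_v$.
\item[(b)] If $\pi\not\cong\pi'$, then it is entire, and it is $O\bigl((Q(1+|s|))^{c}\bigr)$ for $-1\le\operatorname{Re}s\le3$. The constants depend only on $n$ and $F$.
\end{itemize}
By (a), statement (b) also holds for the function $L^S(s,\pi\times\tilde\pi')$ obtained by omitting the factors at $S$.

Let $\bl=(\lambda_v)_{v\notin S}$ run over the families of partitions with at most $n$ parts, almost all of them empty. Writing $s_\lambda$ for the Schur polynomial, we put
$$\|\bl\|=\prod_vq_v^{|\lambda_v|},\qquad s_{\bl}(\pi)=\prod_vs_{\lambda_v}(\alpha_v(\pi)).$$

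\begin{prop}\label{indep}
There is $c_0=c_0(n,F)$ with the following property. If $\pi_1,\dots,\pi_m\in\mathcal A(S,Q)$ are distinct and $m\le Q$, then there are $\bl_1,\dots,\bl_m$ with $\|\bl_j\|\le Q^{c_0}$ and $\det\bigl(s_{\bl_j}(\pi_i)\bigr)\ne0$.
\end{prop}

\begin{proof}
Fix a smooth function $\psi\ge0$, supported in $[1/2,2]$, with $\psi(1)=1$. Its Mellin transform $\hat\psi$ is entire and decays rapidly in vertical strips. For $X\ge1$ let
$$G_{ij}=\sum_{\bl}s_{\bl}(\pi_i)\,\overline{s_{\bl}(\pi_j)}\,\psi(\|\bl\|/X).$$
Cauchy's identity $\sum_\lambda s_\lambda(x)s_\lambda(y)T^{|\lambda|}=\prod_{i,j}(1-x_iy_jT)^{-1}$ and Mellin inversion give
$$G_{ij}=\frac1{2\pi\sqrt{-1}}\int_{\operatorname{Re}s=3}L^S(s,\pi_i\times\tilde\pi_j)\,\hat\psi(s)\,X^s\,ds.$$
Here the sum over $\bl$ converges absolutely, by (a) and the Cauchy--Schwarz inequality. If $i\ne j$, we move the contour to $\operatorname{Re}s=-1$ using (b). This gives $|G_{ij}|\le Q^{c_1}/X$ for some $c_1=c_1(n,F)$.

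Choose a place $v_0$ above a rational prime in $(Q,2Q]$. Then $v_0\notin S$ and $q_{v_0}\le(2Q)^{[F:\QQ]}$. Let $h$ be the least positive integer such that $X:=q_{v_0}^{nh}$ exceeds $Q^{c_1+1}$. Let $\bl$ be the family which is $(h,\dots,h)$ at $v_0$ and empty elsewhere. Then $\|\bl\|=X$, and $|s_{\bl}(\pi_i)|=1$ because the central character of $\pi_i$ is unitary. Hence
$$G_{ii}\ge1>\sum_{j\ne i}|G_{ij}|,$$
and $(G_{ij})$ is invertible. It follows that the $m$ vectors $(s_{\bl}(\pi_i))_{\|\bl\|\le2X}$ are linearly independent. Since $2X$ is at most a fixed power of $Q$, any non-zero maximal minor proves the proposition.
\end{proof}

\section{Counting arithmetic points}\label{counting}

\subsection{Arithmetic representations}
Fix an integer $w\ge1$.

\begin{defi}
We say that $\pi\in\mathcal A(S,Q)$ is \emph{arithmetic of weight $w$} if the following hold.
\begin{itemize}
\item[(i)] For all $v\notin S$, the entries of $\beta_v(\pi):=q_v^{w/2}\alpha_v(\pi)$ are algebraic integers, and all their conjugates have absolute value at most $q_v^w$.
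\item[(ii)] The coefficients of the monic polynomials $P_v(\pi)$ with roots $\beta_v(\pi)$, for $v\notin S$, generate a number field $E(\pi)$.
\item[(iii)] There is a continuous semisimple $\rho_\pi:G_{F,S}\to\GL_n(\Qpbar)$ such that $\rho_\pi(\Frob_v)$ has characteristic polynomial $\iota P_v(\pi)$ for all $v\notin S$. Here $\Frob_v$ is a geometric Frobenius.
\end{itemize}
\end{defi}

\begin{examp}\label{regular}
Let $F$ be totally real or CM and let $\Pi\in\Sigma(N)$. Let $S$ be the set of places dividing $NpD_F$. By Clozel's purity lemma \cite[Lem.\,4.9]{Clozel}, we have
$$\Pi\otimes|\det|^{(1-n)/2}=\pi\otimes|\det|^{-w_0/2},$$
where $\pi$ is unitary and $w_0\in\ZZ$ depends only on $\xi$. We have $\pi\in\mathcal A(S,Q)$ for an integer $Q\asymp N^{[F:\QQ]}$ which is independent of $\Pi$.

For $v\notin S$, the polynomial with roots $q_v^{w_0/2}\alpha_v(\pi)$ is the usual Hecke polynomial of $\Pi$. Its coefficients lie in $\QQ(\Pi)$. By \cite{HLTT}, \cite{Scholze}, the representation $\rho_\Pi$ is unramified at $v$, and $\iota$ maps this polynomial to the characteristic polynomial of $\rho_\Pi(\Frob_v)$.

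The Hecke eigenvalues of $\Pi$ occur in Betti cohomology with coefficients of weight $\xi$. After multiplication by a power of $q_v$ which depends only on $\xi$, the standard Hecke operators at $v$ preserve a lattice in this cohomology. So a fixed power of $q_v$ makes the roots integral. The Galois conjugates of $\Pi$ are cuspidal and regular algebraic of conjugate weights \cite[Thm.\,3.13]{Clozel}. The Satake parameters of a unitary cuspidal representation are bounded by $q_v^{1/2}$ \cite{JS}. So the conjugates of the roots are bounded by a fixed power of $q_v$.

Therefore, for an integer $j$ depending only on $\xi$, the representation $\pi$ is arithmetic of weight $w=w_0+2j$. Moreover $E(\pi)\subset\QQ(\Pi)$, and $\rho_\pi$ is the Tate twist $\rho_\Pi(-j)$.
\end{examp}

\begin{examp}
Regularity is not required. Suppose that, outside $S$, the local factors of an abelian variety over $F$ are those of a cuspidal representation $\pi\in\mathcal A(S,Q)$. Then $\pi$ is arithmetic of weight $1$ and $E(\pi)=\QQ$.
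\end{examp}

\subsection{The main estimate}

\begin{thm}\label{count}
There is $C_0=C_0(F,n,w,d,L)$ with the following property. Let $a\ge1$, and let $\tau:G_{F,S}\to\GL_n(\OO/\varpi^a)$ be continuous, with reduction $\rhobar$. Let $\Sigma$ be the set of $\pi\in\mathcal A(S,Q)$ which are arithmetic of weight $w$, satisfy $[E(\pi):\QQ]\le d$, and are such that $\rho_\pi$ has a model lifting $\tau$. Then
$$\min(|\Sigma|,Q)<2d\binom{t+J}{t},\qquad\text{where}\quad t=t(\rhobar),\quad J=\Bigl\lfloor\frac{C_0\log Q}{a}\Bigr\rfloor.$$
\end{thm}

\begin{proof}
Let $m=\min(|\Sigma|,Q)$, which we may assume to be positive. Choose distinct $\pi_1,\dots,\pi_m\in\Sigma$, and choose $\bl_1,\dots,\bl_m$ as in Proposition \ref{indep}. Put
$$b_{\bl}(\pi)=\prod_vs_{\lambda_v}(\beta_v(\pi))=\|\bl\|^{w/2}s_{\bl}(\pi),\qquad\Delta=\det\bigl(b_{\bl_j}(\pi_i)\bigr).$$
Then $\Delta\ne0$. For each $\bl$, the number $b_{\bl}(\pi)$ is a universal polynomial over $\ZZ$ in the coefficients of the $P_v(\pi)$. In particular, it is an algebraic integer in $E(\pi)$.

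Let $M$ be a finite Galois extension of $\QQ$ containing all the $E(\pi_i)$. We will estimate the mean value $V$ of $\val(\iota\sigma\Delta)$ over $\sigma\in\Gal(M/\QQ)$ from both sides.

The polynomial $s_\lambda$ is a sum of at most $n^{|\lambda|}$ monomials of degree $|\lambda|$, and $n\le q_v^n$. Hence $|\sigma b_{\bl}(\pi_i)|\le\|\bl\|^{w+n}$, and so
$$|\sigma\Delta|\le m!\,Q^{c_0(w+n)m}\le Q^{c_2m},\qquad c_2=1+c_0(w+n).$$
The norm of $\Delta$ from $M$ to $\QQ$ is a non-zero integer, and so its absolute value is at least the power of $p$ dividing it. This gives
\begin{equation}\label{upper}
V\le\frac{c_2\,m\log Q}{\log p}.
\end{equation}

For the lower bound, let $\tilde\rho$ be as in Lemma \ref{coordinates}. Let $f_j\in\OO[[X_1,\dots,X_t]]$ be the value of the universal polynomial for $b_{\bl_j}$ at the characteristic polynomials of the $\tilde\rho(\Frob_v)$. For each $i$ there is then $x_i\in(\varpi^a\OO)^t$ with $\iota b_{\bl_j}(\pi_i)=f_j(x_i)$ for all $j$.

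Let $r(\sigma)$ be the number of $i$ such that $\sigma$ is trivial on $E(\pi_i)$. For these $i$, the $i$-th row of the matrix $\bigl(\iota\sigma b_{\bl_j}(\pi_i)\bigr)$ is $(f_1(x_i),\dots,f_m(x_i))$. The remaining rows are integral. The mean value of $r(\sigma)$ is $\sum_i[E(\pi_i):\QQ]^{-1}$, which is at least $m/d$. Applying Lemma \ref{det} for each $\sigma$ and averaging, we get
\begin{equation}\label{lower}
V\ge\frac{a(J+1)}{e}\left(\frac md-\binom{t+J}{t}\right).
\end{equation}

Take $C_0=2dec_2/\log p$. If $m\ge2d\binom{t+J}{t}$, then \eqref{upper} and \eqref{lower} imply $J+1\le C_0\log Q/a$. This contradicts the definition of $J$.
\end{proof}

\section{Applications}\label{applications}

We return to the setting of the introduction. We take $S$ and $Q$ as in Example \ref{regular} and $L$ as in Lemma \ref{model}. Each $\Sigma(N)$ is finite, so we may assume that $N$ is large. A fixed Tate twist does not affect the statements, so we will not distinguish between $\rho_\Pi$ and $\rho_\pi$. We have
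$$|S|\ll s=1+\omega(N)\ll\frac{\log N}{\log\log N}.$$

Suppose that $\tau:G_{F,S}\to\GL_n(\OO/\varpi^a)$ has reduction $\rhobar$, and that $t(\rhobar)\le T$. By Theorem \ref{count} and Lemma \ref{binom}, there is a constant $C_1$ such that the number of $\Pi\in\Sigma(N)$ with a model lifting $\tau$ is at most
\begin{equation}\label{master}
2d\,\exp\phi\bigl(T,\ C_1a^{-1}\log N\bigr),
\end{equation}
provided that this quantity is at most $Q$. This proviso holds in each application below, because there \eqref{master} is at most $N^{1/2}$ for large $N$.

\subsection{Deformations of a given representation}

\begin{proof}[Proof of Theorem \ref{A}]
(i) We may assume that $\varepsilon<1/2$. We may also assume that $\tau$ factors through $G_{F,S}$, since otherwise there is nothing to count. The field $M$ cut out by $\rhobar$ has degree at most $|\GL_n(\FF)|$ over $F$. Lemmas \ref{tangent} and \ref{cft} give $t(\rhobar)\le C_2\log N$, with $C_2$ independent of $\tau$. By homogeneity, \eqref{master} is equal to $2d\,N^{\phi(C_2,C_1/a)}$. The exponent is less than $\varepsilon$ when $a$ is large.

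(ii) Let $M$ be the field cut out by $\bar r$. We may assume that it is unramified at the finite places outside $S$. Since $M$ does not depend on $N$, Lemma \ref{cft} gives $g(M)\ll s$.

If $\rhobar$ is the reduction of a model of one of the representations being counted, then $\rhobar(G_{M,S})$ is unipotent, and hence a $p$-group. By Lemma \ref{tangent} there are $\exp(O(s))$ possibilities for $\rhobar$, and each has $t(\rhobar)\ll s$. We apply \eqref{master} to each of them with $a=1$, and use \eqref{phi}. The total is $\exp\bigl(O(s\log(2+s^{-1}\log N))\bigr)$, as required.
\end{proof}

\subsection{Newforms with rational coefficients}
Let $F=\QQ$, $n=2$, $d=1$ and $p=2$. The $2$-adic representation of a rational newform is defined over $\QQ_2$, so here we may take $L=\QQ_2$. Put
$$B(N)=\sum_K|\Cl(K)[2]|,$$
where $K$ runs over the isomorphism classes of cubic fields whose discriminant $D_K$ divides $1944N$.

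\begin{prop}\label{level}
For every $\varepsilon>0$ there is $\eta>0$, depending on $k$ and $\varepsilon$, such that $r_k(N)\le N^\varepsilon$ for all large $N$ with $B(N)\le N^\eta$.
\end{prop}

\begin{proof}
We may assume that $\varepsilon<1/2$. For each newform choose a model, with reduction $\rhobar:G_{\QQ,S}\to\GL_2(\FF_2)\cong S_3$. If the image of $\rhobar$ has order at most $2$, then its semisimplification is trivial. By Theorem \ref{A}(ii) there are $N^{o(1)}$ such newforms.

Otherwise the action on the three non-zero vectors is transitive. It defines a cubic field $K$, which determines $\rhobar$ up to conjugation. We claim that $D_K$ divides $1944N=2^33^5N$. The exponent of a prime $\ell$ in a cubic discriminant is at most $3$ if $\ell=2$, at most $5$ if $\ell=3$, and at most $2$ if $\ell\ge5$. Let $\ell\ge5$. If $\ell\nmid N$, then $K$ is unramified at $\ell$. If $\ell$ divides $N$ exactly once, then inertia at $\ell$ acts unipotently \cite{Carayol}. Its image under $\rhobar$ then has order at most $2$, and so $\ell^2\nmid D_K$. This proves the claim.

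Thus there are at most $N^\eta$ possibilities for $K$, and each has $|\Cl(K)[2]|\le N^\eta$. By Lemma \ref{cft}, $g(K)\le\eta\log_2N+O(s)$.

Let $M$ be the Galois closure of $K$. If $M\ne K$, let $K'$ be its quadratic subfield and let $\gamma$ generate $\Gal(M/K)$. The $\FF_2[S_3]$-module $W=\Hom(G_{M,S},\FF_2)$ decomposes as $W^{A_3}\oplus W'$, where $W'$ is a sum of copies of the two-dimensional simple module. So $\dim W'\le2\dim W^\gamma$. The inflation--restriction sequence gives $\dim W^{A_3}=g(K')$ and $\dim W^\gamma\le g(K)+1$. Genus theory and Lemma \ref{cft} give $g(K')\ll s$. Hence, whether or not $M=K$,
$$g(M)\le2\eta\log_2N+O(s).$$

By Lemma \ref{tangent}, $t(\rhobar)\le4(g(M)+6)$, which is at most $12\eta\log N$ for large $N$. After conjugating the models, we may assume that $\rhobar$ depends only on $K$. Applying \eqref{master} with $a=1$ and with $\eta$ small, we obtain
$$r_k(N)\le N^{o(1)}+2N^{\eta+\phi(12\eta,\,C_1)}.$$
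The last exponent tends to $0$ with $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Davenport and Heilbronn \cite{DH} proved that there are $O(Y)$ cubic fields with $|D_K|\le Y$. Bhargava \cite{Bhargava} proved that the mean value of $|\Cl(K)[2]|$ over these fields is bounded. Hence $\sum_{|D_K|\le Y}|\Cl(K)[2]|\ll Y$.

A given $D_K$ divides $1944N$ for at most $1944X/|D_K|$ integers $N\le X$. By partial summation,
$$\sum_{N\le X}B(N)\ll X\log X.$$
Let $\eta\le1$ be as in Proposition \ref{level}. The number of $N$ with $X^{1/2}\le N\le X$ and $B(N)>N^\eta$ is then $O(X^{1-\eta/2}\log X)$. This proves the first assertion, with $\delta=\eta/3$.

For the second assertion take $\varepsilon=1/2$. At the exceptional levels we use the trivial bound $r_k(N)\le\dim S_k(\Gamma_0(N))\ll N\log(2N)$. This gives
$$\sum_{N\le X}r_k(N)\ll X^{3/2}+X^{2-\delta}\log X.\qedhere$$
\end{proof}

\subsection{Arbitrary rank and degree}

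\begin{proof}[Proof of Theorem \ref{C}]
Fix $r$. The discriminant of a number field of degree at most $r$ which is unramified outside $NpD_F$ divides a fixed power of $NpD_F$. By the divisor bound and the conjecture, $\overline\QQ$ contains only $N^{o(1)}$ such fields.

We apply this first to the field $M$ cut out by the reduction $\rhobar$ of a model of $\rho_\Pi$. Its degree is bounded, and it determines $\rhobar$ up to a bounded number of possibilities. So there are $N^{o(1)}$ possibilities for $\rhobar$.

We apply it next to the cyclic extensions of $M$ of degree $p$ which are unramified outside $S$ and the infinite places. There are $(p^{g(M)}-1)/(p-1)$ of these. Hence $g(M)=o(\log N)$, uniformly in $M$, and Lemma \ref{tangent} gives $t(\rhobar)=o(\log N)$. By \eqref{master} with $a=1$, each $\rhobar$ accounts for $N^{o(1)}$ elements of $\Sigma(N)$.
\end{proof}

\end{document}
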